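\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}\def\lam{\lambda}\def\ka{\kappa}
\def\d{\,{\rm d}}\def\e{{\rm e}}
\def\bE{\mathbb E}\def\bN{\mathbb N}\def\bQ{\mathbb Q}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cU{\mathcal U}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[The sharp energy threshold]{The sharp additive energy threshold for the metric Poissonian property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(N)$ be the additive energy of the first $N$ elements of a set of natural numbers. We show that the set is metric Poissonian if, for some $c>2$,
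\[
E(N)\ll\frac{N^3}{\log N}\exp\Bigl(-c\sqrt{\frac{\log_2N\,\log_4N}{\log_3N}}\Bigr),
\]
where $\log_t$ is the $t$-fold logarithm. No density hypothesis is needed. The constant $2$ is best possible: the statement is false for every $c<2$. In both directions the threshold comes from the largest GCD sum of about $\sqrt{\log N}$ integers.
\end{abstract}
\maketitle

\section{Introduction}

The metric Poissonian property asks that almost every dilate of a set of integers should have, modulo $1$, the pair correlations of a random sequence. Since the work of Aistleitner, Larcher and Lewko \cite{ALL}, it has been known to follow from a sufficiently small additive energy. In this article we determine how small the energy has to be.

Let $\cA\subseteq\bN$ be infinite, and let $A$ consist of its $N$ smallest elements. For $\alpha\in[0,1]$ and $s>0$ put
\[
F(\alpha)=F(\alpha,s,N)=N^{-1}\#\{(a,a')\in A^2:\ a\ne a',\ \|\alpha(a-a')\|\le s/N\},
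\]
where $\|\cdot\|$ is the distance to the nearest integer. We call $\cA$ \emph{metric Poissonian} if, for almost all $\alpha$, we have $F(\alpha,s,N)\to2s$ for every $s>0$. The \emph{additive energy} $E=E(N)$ counts the solutions of $a_1+a_2=a_3+a_4$ in $A$, and we write $\widetilde E=E/N^3$.

Rudnick and Sarnak \cite{RS} proved that the $k$th powers are metric Poissonian for $k\ge2$, and it was shown in \cite{ALL} that any bound $\widetilde E\ll N^{-\eps}$ is sufficient. On the other side, the primes have $\widetilde E\asymp(\log N)^{-1}$ and are not metric Poissonian \cite{Wal}. Lachmann and Technau \cite{LT} gave further such sets with $\widetilde E\asymp(\log N\log_2N\cdots\log_tN)^{-1}$, for any $t$. Our starting point is the main theorem of Bloom, Chow, Gafni and Walker \cite{BCGW}.

\begin{thm}[\cite{BCGW}]\label{old}
Suppose that for some $\eps>0$ we have $\widetilde E\ll(\log N)^{-2-\eps}$, and that $\cA\cap[1,X]$ has density $\gg(\log N)^{-2-2\eps}$ in $[1,X]$, where $N=|\cA\cap[1,X]|$. Then $\cA$ is metric Poissonian.
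\end{thm}

Those authors asked whether, for regularly varying energies, the property is equivalent to the convergence of $\sum\widetilde E(N)/N$. Aistleitner, Lachmann and Technau \cite{ALT} showed that convergence is not necessary. As for sufficient conditions, Bloom and Walker \cite{BW} dispensed with the density hypothesis when $\widetilde E\ll(\log N)^{-C}$ for a large constant $C$, and conjectured that every $C>1$ is admissible. Bera and Malavika \cite{BM} obtained $C=14.71$.

\medskip
To state our results, let
\[
\cL(x)=\exp\sqrt{\frac{\log x\,\log_3x}{\log_2x}}
\]
for large $x$. Thus $\cL(\log N)$ grows more slowly than any power of $\log N$, but faster than any power of $\log\log N$.

\begin{thm}\label{main}
Suppose that $\sum_N\widetilde E(N)\cL(\log N)^{2+\eps}/N$ converges for some $\eps>0$. Then $\cA$ is metric Poissonian. In particular, this is so if for some $\eps>0$
\[
E\ll\frac{N^3}{(\log N)\,\cL(\log N)^{2+\eps}}.
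\]
\end{thm}

The exponent $2$ cannot be reduced.

\begin{thm}\label{sharp}
There is a set $\cA$ with
\[
E\ll_\eps\frac{N^3}{(\log N)\,\cL(\log N)^{2-\eps}}\qquad\text{for every }\eps>0,
\]
such that $\limsup_{N\to\infty}F(\alpha,1,N)=\infty$ for almost all $\alpha$.
\end{thm}

Theorem \ref{main} contains Theorem \ref{old} and the conjecture of Bloom and Walker, while Theorem \ref{sharp} shows that the convergence of $\sum\widetilde E(N)/N$ is not sufficient. Together they place the threshold at
\[
N^3(\log N)^{-1}\cL(\log N)^{-2+o(1)}.
\]
We do not resolve the $o(1)$. It matches the uncertainty in the theorem of de la Bret\`eche and Tenenbaum \cite{BT}, which builds on work of Bondarenko and Seip \cite{BS} and says that the largest normalised GCD sum of $M$ integers is $\cL(M)^{2\sqrt2+o(1)}$. Our examples are built from about $\sqrt{\log N}$ arithmetic progressions whose common differences have an extremal GCD sum. Note that $\cL(\sqrt x)^{2\sqrt2}=\cL(x)^{2+o(1)}$.

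We deduce Theorem \ref{main} from an estimate for finite sets.

\begin{thm}\label{deviation}
Fix $s,\eta>0$ and $0<\eps<1/10$. For every set $A$ of $N$ natural numbers, with $N$ large,
\[
\mu\{\alpha\in[0,1]:|F(\alpha)-2s|>\eta\}\ll\cL(\log N)^{2+6\eps}\widetilde E+(\log N)^{-1-\eps/2}.
\]
\end{thm}

Section \ref{s2} collects the results that we quote. In section \ref{s3} we adapt Schmidt's trick \cite{Sch}, as used in \cite{BCGW}, to arbitrary sets. This leaves a truncated GCD sum. In section \ref{s4} we split $A$ into nearly independent pieces of small doubling. Sections \ref{s5} and \ref{s6} treat the small primes, which produce the main term, and the large primes. There we use the random multiplicative model of Lewko and Radziwi\l\l\ \cite{LR}, which was brought to this problem in \cite{BW}. Theorems \ref{main} and \ref{deviation} are proved in section \ref{s7}, and Theorem \ref{sharp} in section \ref{s8}.

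Regarding notation, $\mu$ is Lebesgue measure, $\e(x)=e^{2\pi ix}$, and $v_p$ is the $p$-adic valuation. The functions $\omega$ and $\Omega$ count prime factors without and with multiplicity. We write $nS$ for an $n$-fold sumset and $\lam\cdot S$ for a dilate. For a positive rational $\lam=a/b$ in lowest terms, put
\[
H(\lam)=ab,\qquad\hgt(\lam)=\max(a,b)\ge H(\lam)^{1/2},
\]
so that $H(m/n)^{-1/2}=(m,n)/\sqrt{mn}$. We always take $N$ large, and set
\[
K=\log N,\qquad\ka=\log K,\qquad T=\exp(\ka^4).
\]
Finally, $r(x)=\#\{(a,a')\in A^2:a-a'=x\}$ for $x\in\bQ$, and $R(\lam)=\sum_{n\ge1}r(n)r(\lam n)$. Implied constants may depend on fixed parameters such as $s,\eta,\eps$. Those in exponents, as in $K^{O(1)}$, are absolute unless stated otherwise.

\section{Tools}\label{s2}

For finite $Q\subset\bN$ let $G(Q)=|Q|^{-1}\sum_{d,d'\in Q}(d,d')/\sqrt{dd'}$.

\begin{thm}[{\cite[Th\'eor\`eme 1.1]{BT}, \cite[Theorem 5]{ABS}}]\label{gal}
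As $M\to\infty$ we have $\sup_{|Q|=M}G(Q)=\cL(M)^{2\sqrt2+o(1)}$. Moreover, if $(c_\lam)$ is a real sequence supported on at most $M$ positive rationals, then
\[
\sum_{\lam,\lam'}c_\lam c_{\lam'}H(\lam/\lam')^{-1/2}\le\cL(M)^{2\sqrt2+o(1)}\sum_\lam c_\lam^2.
\]
\end{thm}

(The second assertion is stated in the literature for integers; one simply clears denominators.)

\begin{thm}[Roche-Newton and Rudnev \cite{RR}; see {\cite[Theorem 3]{BW}}]\label{rr}
We have $\sum_\lam R(\lam)^2\ll N^6\log N$.
\end{thm}

\begin{thm}[Sanders {\cite[Theorem 1.1]{San}}]\label{sanders}
Let $S\subset\bZ$ be finite, with $|S+S|\le L|S|$ and $L\ge3$. Then $2S-2S$ contains a proper symmetric generalised arithmetic progression of dimension $O(\log^6L)$ and size at least $\exp(-O(\log^6L\,\log\log2L))|S|$.
\end{thm}

\begin{thm}[Koukoulopoulos and Maynard \cite{KM}]\label{ds}
If $\delta(q)\ge0$ and $\sum_q\varphi(q)\delta(q)=\infty$, then for almost all $\alpha$ there are infinitely many reduced fractions $c/q$ with $|\alpha-c/q|\le\delta(q)$.
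\end{thm}

Let $E(B,B')$ count the solutions of $b_1-b_2=b_1'-b_2'$ with $b_i\in B$ and $b_i'\in B'$, and put $E(B)=E(B,B)$. We use the following standard facts about finite sets, with $L\ge2$; see \cite{TV}.
\begin{itemize}
\item The triangle inequality: $|B||B'-B''|\le|B-B'||B-B''|$.
\item Pl\"unnecke--Ruzsa and covering: if $S=B-B$ and $|S|\le L|B|$, then $|kB-lB|\le L^{k+l}|B|$, and $nS$ is covered by $L^{2n+1}$ translates of $S$.
\item Balog--Szemer\'edi--Gowers: if $E(B)\ge|B|^3/L$, then some $B'\subseteq B$ has $|B'|\ge L^{-O(1)}|B|$ and $|B'-B'|\le L^{O(1)}|B|$.
\end{itemize}
Some set $B\cap(x+B')$ has at least $E(B,B')/(|B||B'|)$ elements, so the triangle inequality gives
\begin{equation}\label{common}
E(B,B')\,|B-B'|\le|B||B'||B-B||B'-B'|.
\end{equation}

Let $\Xi$ be the compact group of characters of the discrete group $\bQ$, with its Haar probability measure. A positive rational $\lam$ acts on $\Xi$ by $(\lam\xi)(x)=\xi(\lam x)$, and this action preserves the measure. Put $\widehat B(\xi)=\sum_{x\in B}\xi(x)$ and $f=|\widehat A|^2$. Then
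\[
\int f=N,\qquad\int f^2=E,\qquad\int|\widehat B(\xi)|^2|\widehat{B'}(\lam\xi)|^2\d\xi=E(B,\lam\cdot B').
\]

The next lemma combines Chang's induction on primes \cite{Cha} with the proof of Rio's martingale inequality \cite{Rio}. Related estimates for fractions appear in \cite{BMay}.

\begin{lemma}\label{fractions}
Let $\cD\subset\bN$ be finite, and for $d\in\cD$ let $x_d$ be a rational with denominator exactly $d$. For every even $q\ge2$,
\[
\Bigl\|\sum_{d\in\cD}\xi(x_d)\Bigr\|_q^2\le\sum_{d\in\cD}(q-1)^{\omega(d)}.
\]
\end{lemma}

\begin{proof}
Given a prime $p$, write a trigonometric polynomial on $\Xi$ as $\Psi=\Psi_0+\Psi_1+\cdots$, where $\Psi_i$ collects the frequencies whose denominator is exactly divisible by $p^i$. Let $i\ge1$, put $\Phi=\Psi_0+\dots+\Psi_{i-1}$, and consider $\beta(t)=\|\Phi+t\Psi_i\|_q^q$.

No frequency of $|\Phi|^{q-2}\overline\Phi$ has denominator divisible by $p^i$, so $\beta'(0)=0$. By H\"older's inequality $\beta''\le q(q-1)\beta^{1-2/q}\|\Psi_i\|_q^2$. If $\Phi\ne0$ it follows that $(\beta^{2/q})''\le2(q-1)\|\Psi_i\|_q^2$. Hence $\|\Phi+\Psi_i\|_q^2\le\|\Phi\|_q^2+(q-1)\|\Psi_i\|_q^2$, which is trivial if $\Phi=0$. Therefore
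\[
\|\Psi\|_q^2\le\|\Psi_0\|_q^2+(q-1)\sum_{i\ge1}\|\Psi_i\|_q^2.
\]
Apply this to each prime in turn.
\end{proof}

\section{Schmidt's trick for arbitrary sets}\label{s3}

The aim of this section is the following reduction.

\begin{prop}\label{reduction}
For fixed $s,\eta>0$ we have
\[
\mu\{\alpha:|F(\alpha)-2s|>\eta\}\ll N^{-3}\sum_{\hgt(\lam)\le T}\frac{R(\lam)}{\hgt(\lam)}+K^{-2}.
\]
\end{prop}

In \cite{BCGW} one discards the fractions $u/n$ for which $(u,n)$ is large. For a sparse set this may cost too much, so we attend only to those primes at which $n$ is unusual.

Let $\cS=\{n\ge1:r(n)>0\}$. For $n\in\cS$ and a prime $p$, consider the elements of $\cS$ that have the same valuations as $n$ at all primes below $p$. Let $c(n,p)$ be the most frequent value of $v_p$ among them, taking the least in case of a tie. Put
\[
\cP(n)=\{p:v_p(n)\ne c(n,p)\}.
\]
At each $p\in\cP(n)$ the number of elements agreeing with $n$ is at least halved. As $|\cS|\le N^2$, we get $|\cP(n)|\le3K$.

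For $m,n\in\cS$, write $m/n=a/b$ in lowest terms, and factorise $a=a_0a_1a_2$ and $b=b_0b_1b_2$. Here $a_1b_1$ is composed of primes in $\cP(m)\setminus\cP(n)$, and $a_2b_2$ of primes in $\cP(n)\setminus\cP(m)$, while $a_0b_0$ contains the remaining primes. Set
\[
J=\lceil20\ka\rceil,\qquad W=(7K)^{2J}=\exp(O(\ka^2)),\qquad T_0=\exp(\ka^3).
\]

\begin{lemma}\label{decode}
Given $n$, $a_1$ and $b_1$, there are at most $W$ possible $m\in\cS$ with $\Omega(ab)\le J$. The same holds for $n$, given $m$, $a_2$ and $b_2$.
\end{lemma}

\begin{proof}
There are at most $(6K+1)^J$ choices for the part of $a/b$ supported on $\cP(n)$. Having fixed it, we determine $v_p(m)$ for the primes $p$ in increasing order. When we reach $p$, we know $c(m,p)$.

If $p\in\cP(n)$ or $p\mid a_1b_1$, then we already know $v_p(m)$. Otherwise $v_p(m)$ equals $v_p(n)$ or $c(m,p)$, and there is a decision to make only if these differ. The first option puts $p$ in $\cP(m)$, so it is taken at most $3K$ times. The second forces $p\mid ab$, so it is taken at most $J$ times. There are thus at most $(3K+J+1)^J$ sequences of decisions. The second claim is symmetric.
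\end{proof}

Let $\cU_n$ be the set of residues $u$ modulo $n$ that are not divisible by any $d\mid n$ which is composed of primes in $\cP(n)$ and has $d>T_0$ and $\Omega(d)\le J$. There are at most $W$ such $d$, so $|\cU_n|\ge(1-W/T_0)n$. Define
\[
\cE_n=\bigcup_{u\in\cU_n}\Bigl[\frac{u-s/N}n,\frac{u+s/N}n\Bigr]\bmod1,\qquad F^*=\frac2N\sum_{n\in\cS}r(n)1_{\cE_n}.
\]
Then $0\le F^*\le F$ and $\int F=2s(1-1/N)$, and
\begin{equation}\label{L1}
\int(F-F^*)\ll W/T_0\ll K^{-2}.
\end{equation}
Say that $m$ and $n$ are \emph{linked} if $u/n\equiv v/m\pmod1$ for some $u\in\cU_n$ and $v\in\cU_m$.

\begin{lemma}\label{far}
The sum of $r(m)r(n)/\hgt(m/n)$ over linked pairs with $\hgt(m/n)>T$ is $O(N^3K^{-2})$.
\end{lemma}

\begin{proof}
Pairs with $\hgt(m/n)>N^3$ contribute at most $N$. By Cauchy--Schwarz and Theorem \ref{rr}, the other pairs with $\Omega(ab)>J$ contribute
\[
\ll(N^6K)^{1/2}\Bigl((2/3)^J\sum_{a,b\le N^3}\frac{(3/2)^{\Omega(ab)}}{ab}\Bigr)^{1/2}\ll N^3K^2(2/3)^{J/2}\ll N^3K^{-2}.
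\]
We may therefore assume that $a,b\le N^3$ and $\Omega(ab)\le J$.

Sort the pairs into $O(K^3)$ classes according to dyadic ranges $H_i\le a_ib_i<2H_i$. By Lemma \ref{decode}, within a class each $n$ is paired with $O(KWH_1)$ values of $m$, and each $m$ with $O(KWH_2)$ values of $n$. By Cauchy--Schwarz, the class contributes
\[
\ll KW(H_1H_2)^{1/2}E\,(H_0H_1H_2)^{-1/2}\le KWN^3H_0^{-1/2}.
\]
This disposes of all pairs with $a_0b_0>T_0$.

If $u/n\equiv v/m\pmod 1$, then $b\mid u$ and $a\mid v$. Linked pairs therefore have $b_2\le T_0$ and $a_1\le T_0$. By symmetry we may suppose that $b>T$, and then $b_1>T/T_0^2$. Fix $n$, and fix $a_0,b_0,a_1,a_2,b_2$ in one of at most $WT_0^3$ ways. Then $m=x/b_1$ for a fixed rational $x$.

Let $q$ be an even integer with $K\le q\le K+2$, and let $q'$ be its conjugate exponent. Since $\|f\|_1=N$ and $\|f\|_\infty=N^2$, we have $\|f\|_{q'}\ll N$. Summing over $Y\le b_1<2Y$ with $\omega(b_1)\le J$, Lemma \ref{fractions} gives
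\[
\sum_{b_1}r(x/b_1)=\int f(\xi)\sum_{b_1}\xi(x/b_1)\d\xi\le\|f\|_{q'}\Bigl\|\sum_{b_1}\xi(1/b_1)\Bigr\|_q\ll NWY^{1/2}.
\]
As $\hgt(m/n)\ge b_1$ and $\sum_nr(n)\le N^2$, the remaining pairs contribute $O(N^3W^2T_0^4T^{-1/2})$ in total.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
We first estimate overlaps, as in \cite[Lemma 3.1]{BCGW}. Let $k(t)$ be the length of the intersection of two intervals of lengths $2s/(Nm)$ and $2s/(Nn)$ whose centres differ by $t$. This function is non-increasing in $|t|$, and has integral $4s^2/(N^2mn)$. The differences $u/n-v/m$ represent each multiple of $1/[m,n]$ modulo $1$ at most $(m,n)$ times. Hence arcs with distinct centres contribute at most
\[
(m,n)\sum_{l\ne0}k(l/[m,n])\le mn\int k=4s^2/N^2
\]
to $\mu(\cE_m\cap\cE_n)$. Concentric arcs occur only for linked pairs, and contribute at most $2s/(N\hgt(m/n))$. Thus
\[
\int(F^*)^2\le4s^2+\frac{8s}{N^3}\sum_{m,n\text{ linked}}\frac{r(m)r(n)}{\hgt(m/n)}.
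\]
Since $\int F^*=2s+O(K^{-2})$, Lemma \ref{far} shows that $\int(F^*-2s)^2$ is bounded by a constant times the right-hand side in the proposition. Apply Chebyshev's inequality to $F^*$, and Markov's inequality to $F-F^*$ using \eqref{L1}.
\end{proof}

\section{A decomposition into structured pieces}\label{s4}

We now divide $A$ into pieces of small doubling so that, at most frequencies, one piece nearly dominates. The clustering step is the ball-growing procedure of Linial and Saks \cite{LS}.

\begin{lemma}\label{decomp}
There is an absolute constant $C_0\ge1$ with the following property. Let $1\le h\le\ka^{1/10}$ be an integer, and put $L=K^{C_0h}$. Then there are disjoint sets $B_i\subseteq A$ and disjoint measurable sets $\Sigma_i\subseteq\Xi$ such that
\begin{enumerate}
\item $|B_i|\ge N/L$ and $|B_i-B_i|\le L|B_i|$;
\item $N/K\le|\widehat A|\le K^{C_0/h}|\widehat B_i|$ on $\Sigma_i$;
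\item the integral of $f^2$ over the complement of $\bigcup_i\Sigma_i$ is $O(N^3K^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeated use of the Balog--Szemer\'edi--Gowers theorem gives a partition $A=A_0\cup A_1\cup\dots\cup A_M$ with $E(A_0)\le N^3K^{-2}$, and with $|A_l|\ge NK^{-O(1)}$ and $|A_l-A_l|\le K^{O(1)}N$ for $l\ge1$. In particular $M\le K^{O(1)}$. If $M=0$ there is nothing to prove.

Join two indices $l,l'\ge1$ by an edge if $E(A_l,A_{l'})\ge N^3(MK)^{-6}$. By \eqref{common} and the triangle inequality, $|A_l-A_{l'}|\le K^{O(h)}N$ whenever $l$ and $l'$ are at distance at most $2h$ in this graph.

We partition the vertices into clusters, in several rounds. At the start of a round, let $U$ be the set of vertices not yet in a cluster. Choose $v\in U$, and let $\cN_t$ be the ball of radius $t$ about $v$ in the graph induced on $U$. For some $0\le t<h$ we have $|\cN_{t+1}|\le M^{1/h}|\cN_t|$. Declare $\cN_t$ a cluster, delete $\cN_{t+1}$ from $U$, and repeat until $U$ is empty.

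Each round clusters a proportion at least $M^{-1/h}$ of the vertices available to it, so there are at most $1+M^{1/h}\log M$ rounds. No edge joins two clusters from the same round. Let $B_i$ be the union of the sets $A_l$ in the $i$th cluster. Then (1) holds.

Call $l\ge1$ \emph{active} at $\xi$ if $|\widehat A_l(\xi)|\ge N/(3MK)$. Two given non-adjacent indices are both active on a set of measure at most $81/(NM^2K^2)$. Discard all such sets, as well as the frequencies where $|\widehat A|<N/K$ or $|\widehat A|<3|\widehat A_0|$. Since $f\le N^2$ and $\int f=N$, the integral of $f^2$ over what we have discarded is $O(N^3K^{-2})$.

At a remaining frequency, at most one cluster from each round contains an active index. The clusters with no active index contribute at most $|\widehat A|/3$ to $\widehat A$ in total, and so does $A_0$. Hence
\[
|\widehat A|\le3(1+M^{1/h}\log M)\max_i|\widehat B_i|\le K^{C_0/h}\max_i|\widehat B_i|.
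\]
Assign the frequency to $\Sigma_i$ for the first $i$ attaining the maximum.
\end{proof}

Note that there are at most $L$ pieces, that $\log L\le\ka^2$, and that $|\widehat B_i|\ge N/L^2$ on $\Sigma_i$. Put
\[
X=\lfloor\exp(\ka^7)\rfloor.
\]

\begin{lemma}\label{prog}
Let $B$ be one of the $B_i$, and let $S=B-B$. There is $g\in\bN$ such that
\begin{enumerate}
\item $\{0,\pm g,\dots,\pm Xg\}\subseteq8S$;
\item if $\cD$ is the set of denominators of the fractions $x/g$ with $x\in2S$ and $|x|\le gX$, then for each $t\ge0$ at most $L^6\ka^{21t}$ elements $d\in\cD$ have $\omega(d)\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the least integer for which $S_Y=2S\cap[-Y,Y]$ has at least $\exp(\ka^{20})$ elements. Then $|S_Y|\le\exp(\ka^{20})+2$. A translate of $S$ meets an interval of length $Y$ in at most $|S_Y|$ points. By covering, therefore,
\begin{equation}\label{local}
|nS\cap[-lY,lY]|\le2lL^{2n+1}|S_Y|\qquad(n,l\in\bN).
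\end{equation}
In particular $|S_Y+S_Y|\le4L^9|S_Y|$. By Theorem \ref{sanders}, the set $4S_Y\subseteq8S\cap[-4Y,4Y]$ contains a proper symmetric progression of dimension $O(\ka^{12})$ and size at least $\exp(\ka^{20}/2)$. Its longest side gives (1), with $gX\le4Y$.

For (2), let $D$ be the number of $d\in\cD$ with $\omega(d)\le t$, and for each of them choose a corresponding fraction $x_d$. Let $m=\lceil\ka^{20}\rceil$. By \eqref{local}, the $m$-fold sums of the $x_d$ take at most $8mL^{4m+1}|S_Y|\le L^{6m}$ values. Cauchy--Schwarz and Lemma \ref{fractions} now give
\[
D^2L^{-6}\le\Bigl\|\sum_d\xi(x_d)\Bigr\|_{2m}^2\le(2m)^tD.\qedhere
\]
\end{proof}

The progression yields a rough version of the Balog--Shakan inequality for sums of dilates \cite{BSh}, valid for the large heights that we need.

\begin{lemma}\label{dilates}
Let $B$ and $B'$ be among the $B_i$. Then
\begin{align}
E(B,\lam\cdot B)&\le L^{O(1)}N^3/\hgt(\lam)&&\text{if }\hgt(\lam)\le X,\label{dil1}\\
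E(B,\lam\cdot B')E(B,\lam'\cdot B')&\le L^{O(1)}N^6/\hgt(\lam/\lam')&&\text{if }\hgt(\lam/\lam')\le X.\label{dil2}
\end{align}
\end{lemma}

\begin{proof}
Let $a\le b\le X$ be coprime. Take $g$ from Lemma \ref{prog}, and put $B^+=B+\{0,g,\dots,(b-1)g\}$. Let $m$ be the largest divisor of $g$ composed of primes dividing $b$, and suppose that $B$ meets $w$ classes modulo $m$.

As $g/m$ is coprime to $b$, the set $B^+$ meets $wb$ classes modulo $mb$. So does $a\cdot B^+$, since $(a,mb)=1$. On the other hand, at least $|B|/w$ elements of $b\cdot B$ lie in a single class modulo $mb$. Hence $|a\cdot B^+-b\cdot B|\ge b|B|$.

We have $|B-B^+|\le|9S|\le L^{18}|B|$, so the triangle inequality gives $|a\cdot B-b\cdot B|\ge L^{-18}b|B|$. With \eqref{common} this proves \eqref{dil1}. For \eqref{dil2}, apply the same lower bound to $B'$, and use \eqref{common} together with
\[
|B-\lam\cdot B'||B-\lam'\cdot B'|\ge|B||\lam\cdot B'-\lam'\cdot B'|.\qedhere
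\]
\end{proof}

\section{The small primes}\label{s5}

Let $\chi$ range over the compact group of characters of the multiplicative group $\bQ_{>0}$. Under the Haar probability measure $\d\chi$, the values $\chi(p)$ are independent and uniform on the unit circle. By Bochner's theorem, each real $\psi\in L^2(\Xi)$ determines a non-negative measure $\sigma_\psi$ on this group, of mass $\|\psi\|_2^2$, with
\[
\widehat\sigma_\psi(\lam):=\int\chi(\lam)\d\sigma_\psi=\int\psi(\xi)\psi(\lam\xi)\d\xi.
\]
For $\Theta\subseteq\Xi$ write $f_\Theta=f1_\Theta$. The parallelogram law gives
\begin{equation}\label{par}
\sigma_f\le2\sigma_{f_\Theta}+2\sigma_{f-f_\Theta}.
\end{equation}
For $y\ge2$, let $\cR_y$ be the group generated by the primes $p\le y$, and put
\[
\Pi_y(\chi)=\sum_{\lam\in\cR_y}\frac{\chi(\lam)}{H(\lam)^{1/2}}=\prod_{p\le y}\frac{1-1/p}{|1-\chi(p)p^{-1/2}|^2}>0.
\]

\begin{prop}\label{small}
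For $0<\eps<1/10$ there is $\theta=\theta(\eps)\in(0,1/4)$ such that the following holds with $y=\ka^{1+\theta}$. There is a measurable $\Theta\subseteq\Xi$ with
\[
\|f-f_\Theta\|_2^2\ll N^3K^{-1-\eps},\qquad\int\Pi_y\d\sigma_{f_\Theta}\ll\cL(K)^{2+5\eps}E.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{decomp} with $h=\lceil4C_0/\eps\rceil$. The indices with $|B_i|<NK^{-1/2-\eps}$ satisfy
\[
\sum_i\int_{\Sigma_i}f^2\le K^\eps\sum_i|B_i|^3\le N^3K^{-1-\eps},
\]
and we discard their sets $\Sigma_i$. At most $K^{1/2+\eps}$ indices remain.

For fixed $0<\beta<1$ we have
\begin{equation}\label{rankin}
\sum_{\lam\in\cR_y}H(\lam)^{-\beta}\le\exp(O_\beta(y^{1-\beta})),
\end{equation}
which is $K^{o(1)}$ when $\beta=1/4$ or $\beta=2\theta$. Put $H_1=L^C$, where $C$ is a large absolute constant. Taking $\beta=1/4$ gives
\begin{equation}\label{tail}
\sum_{\lam\in\cR_y,\ \hgt(\lam)>H_1}H(\lam)^{-1/2}\le H_1^{-1/4}K^{o(1)}.
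\end{equation}
Taking $\beta=2\theta$ shows that at most $H_1^{4\theta}K^{o(1)}$ elements of $\cR_y$ have height at most $H_1$. We choose $\theta$ so small that this number is at most $K^\eps$.

Remove from $\Sigma_i$ every $\xi$ such that $\lam\xi\in\Sigma_i$ for some $\lam\in\cR_y$ with $H_1<\hgt(\lam)\le X$. For given $i$ and $\lam$, the measure of these $\xi$ is at most
\[
(L^2/N)^4E(B_i,\lam\cdot B_i)\le L^{O(1)}N^{-1}H(\lam)^{-1/2},
\]
by \eqref{dil1}. By \eqref{tail}, the integral of $f^2$ over everything removed is at most $N^3K^{-2}$ when $C$ is large enough. Let $\Theta$ be the union of what remains of the $\Sigma_i$. The first assertion follows.

Let $\Phi$ be the set of $\lam\in\cR_y$ with $|v_p(\lam)|\le\ka^2$ for all $p$. Ratios of elements of $\Phi$ have height at most $X$. So if $\lam,\lam'\in\Phi$ and both $\lam\xi$ and $\lam'\xi$ lie in $\Theta\cap\Sigma_i$, then $\hgt(\lam/\lam')\le H_1$. Consequently, for every $\xi$, at most $K^{1/2+2\eps}$ elements $\lam\in\Phi$ have $f_\Theta(\lam\xi)\ne0$. Apply Theorem \ref{gal} to the sequence $(f_\Theta(\lam\xi))_{\lam\in\Phi}$ and integrate over $\xi$. Since $2\sqrt2\sqrt{1/2+2\eps}\le2+4\eps$, we obtain
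\[
\sum_{\lam,\lam'\in\Phi}\widehat\sigma_{f_\Theta}(\lam/\lam')H(\lam/\lam')^{-1/2}\ll\cL(K)^{2+5\eps}|\Phi|E.
\]
All terms here are non-negative. An element of $\cR_y$ of height at most $H_1$ has $\sum_p|v_p|\ll\ka$, so it occurs at least $|\Phi|/2$ times as $\lam/\lam'$. This bounds the contribution of such elements to $\int\Pi_y\d\sigma_{f_\Theta}$. By \eqref{tail}, the others contribute $O(E)$.
\end{proof}

\section{The large primes}\label{s6}

For a finite set $P$ of primes, put $Z_P(\chi)=\sum_{p\in P}2\operatorname{Re}\chi(p)/\sqrt p$. In this section we prove the following.

\begin{prop}\label{large}
Fix $\theta\in(0,1/4)$. Let $z=\ka^\nu$ satisfy $\ka^{1+\theta}\le z\le T$, and let $P$ be a set of primes in $(z,z^2]$. For a suitable constant $C_\theta$,
\[
\sigma_f\Bigl\{|Z_P|>C_\theta\,\nu^{-1/80}\sqrt{\ka/\log\ka}\Bigr\}\ll E\exp(-\ka^{4/5})+N^3K^{-2}.
\]
\end{prop}

Observe that $\sum_{p\in P}1/p\le1$. Let $j\le\ka$ be even, and let $\Lambda$ be the set of $\lam$ for which $H(\lam)$ is a product of $j$ distinct primes of $P$. Ratios of elements of $\Lambda$ have height at most $z^{4j}\le\exp(\ka^6)$.

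\begin{lemma}\label{newton}
For an absolute constant $C$ and all $\chi$,
\[
Z_P(\chi)^j\le(C\sqrt j)^j+2^jj!\sum_{\lam\in\Lambda}\chi(\lam)H(\lam)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $x_p=2\operatorname{Re}\chi(p)/\sqrt p$, so that $\sum x_p^2\le4$ and $|x_p|\le2/\sqrt j$. The sum over $\Lambda$ is the elementary symmetric function $e_j$ of the $x_p$. As $j$ is even, we may change all signs and assume that $Z=\sum x_p\ge0$.

Suppose that $Z\le8\sqrt j$. For complex $t$ with $|t|=\sqrt j$ we have
\[
\prod_p|1+tx_p|\le\exp(|t|Z+2|t|^2)\le e^{10j}.
\]
Cauchy's estimate gives $j!|e_j|\le(e^{10}\sqrt j)^j$, and the lemma follows.

Suppose instead that $Z>8\sqrt j$. We claim that $ie_i\ge Ze_{i-1}/2>0$ for $1\le i\le j$. If this holds below $i$, then $0<e_{i-m}\le(\sqrt j/4)^{m-1}e_{i-1}$ for $2\le m\le i$. Newton's identity then gives
\[
|ie_i-Ze_{i-1}|\le\sum_{m=2}^i4(2/\sqrt j)^{m-2}e_{i-m}\le2\sqrt j\,e_{i-1},
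\]
which proves the claim. Hence $j!e_j\ge(Z/2)^j$.
\end{proof}

To prove Proposition \ref{large}, it now suffices to find an even $j$ with $\ka^{5/6}\le j\ll_\theta\nu^{-1/40}\ka/\log\ka$, and a set $\Theta$, such that
\begin{gather}
\|f-f_\Theta\|_2^2\ll E\exp(-\ka^{4/5})+N^3K^{-2},\label{goal1}\\
j!\sum_{\lam\in\Lambda}\widehat\sigma_{f_\Theta}(\lam)H(\lam)^{-1/2}\le(4\sqrt j)^j(E+N^3K^{-2}).\label{goal2}
\end{gather}
Indeed, Lemma \ref{newton} and Markov's inequality then show that the set where $|Z_P|>C'\sqrt j$ has $\sigma_{f_\Theta}$-measure $O(2^{-j}(E+N^3K^{-2}))$, for an absolute constant $C'$. We conclude by \eqref{par}. Let $\nu_0$ be a large absolute constant.

\subsection*{The case $\nu\le\nu_0$}
Apply Lemma \ref{decomp} with $h=1$, and take $\Theta=\bigcup_i\Sigma_i$. Then \eqref{goal1} holds, and
\[
\widehat\sigma_{f_\Theta}(\lam)\le K^{O(1)}\sum_{i,i'}E(B_i,\lam\cdot B_{i'}).
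\]
Fix one of the $K^{O(1)}$ pairs $i,i'$. Put $\rho(\lam)=N^{-3}H(\lam)^{1/2}E(B_i,\lam\cdot B_{i'})$, and let $\lam_0$ maximise $\rho$ on $\Lambda$. For $\lam\in\Lambda$, \eqref{dil2} gives
\[
\rho(\lam)^2\le\rho(\lam)\rho(\lam_0)\le K^{O(1)}\Bigl(\frac{H(\lam)H(\lam_0)}{H(\lam/\lam_0)}\Bigr)^{1/2}\le K^{O(1)}\gcd(H(\lam),H(\lam_0)).
\]
Therefore, for $\ka^{5/6}\le j\le\ka$,
\[
j!\sum_{\lam\in\Lambda}\frac{\rho(\lam)}{H(\lam)}\le K^{O(1)}\Bigl(\sum_{p\in P}\frac2p+\sum_{p\mid H(\lam_0)}\frac2{\sqrt p}\Bigr)^j\le K^{O(1)}\bigl(4\sqrt j\,\ka^{-\theta/2}\bigr)^j.
\]
This yields \eqref{goal2} if $j$ is the least even integer exceeding a large multiple of $\ka/(\theta\log\ka)$.

\subsection*{A sieve lemma}
The remaining case needs some preparation. Let $\widehat\bZ$ be the group of profinite integers, with Haar probability measure $\d u$. For $u\in\widehat\bZ$ and $x\in\bQ$, the value $\e(ux)$ is defined by reducing $u$ modulo the denominator of $x$.

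\begin{lemma}\label{sieve}
Let $\cD$ be as in Lemma \ref{prog}, and let $k$ be an integer with $\ka^{4/5}\le k\le\ka$. Let $\pi$ be a probability measure on $\widehat\bZ$ such that $\int\e(ux)\d\pi=0$ whenever the denominator of $x$ is not in $\cD$. Given residues $c_p$, let $t(u)$ be the product of the primes $p\in P$ with $u\equiv c_p\pmod p$.

Then the following holds for all $u$ outside a set of $\pi$-measure at most $\ka^{-k}$: every divisor of $t(u)$ with $100k$ prime factors is a multiple of some $d\in\cD$ with $\omega(d)>k$.
\end{lemma}

\begin{proof}
In this proof $b$, $d$ and $d'$ are products of distinct primes of $P$, and $\bE$ is expectation with respect to $\pi$. Put $\gamma(d)=\bE\prod_{p\mid d}(1_{p\mid t}-1/p)$. All frequencies of the product have denominator exactly $d$, so $\gamma(d)=0$ unless $d\in\cD$. Also $|\gamma(d)|\le1$, and
\begin{equation}\label{expand}
\pi(b\mid t)=\sum_{dd'=b}\frac{\gamma(d)}{d'},\qquad\sum_{\omega(d')=i}\frac1{d'}\le\frac1{i!}.
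\end{equation}
With $m=\lceil\ka^2\rceil$, Lemma \ref{prog} now gives
\[
\bE\binom{\omega(t)}m\le3L^6\ka^{21m}\le\ka^{22m}.
\]
Since $w^m\le m^m(1+\binom wm)$ for integers $w\ge0$, the $L^m(\pi)$-norm of $\omega(t)+2$ is at most $\ka^{25}$. As $k\le m$, it follows that
\[
\sum_{\omega(d)\le k}|\gamma(d)|\le\bE\Bigl(1+\sum_{p\in P}\bigl(1_{p\mid t}+1/p\bigr)\Bigr)^k\le\ka^{25k}.
\]
Now sum $\pi(b\mid t)$ over those $b$ with $\omega(b)=100k$ that have no divisor $d\in\cD$ with $\omega(d)>k$. By \eqref{expand}, the result is at most $\ka^{25k}/(99k)!\le\ka^{-k}$.
\end{proof}

\subsection*{The case $\nu>\nu_0$}
Set
\[
h=\lfloor\nu^{1/40}\rfloor\le\ka^{1/10},\qquad k=\Bigl\lceil\frac{5C_0\ka}{h\log\ka}\Bigr\rceil,\qquad j=10^4k,
\]
and apply Lemma \ref{decomp}. We have $z^j\ge K^{\nu/h}$ and $L=K^{C_0h}$. So if $\nu_0$ is large enough, each factor $L^{O(1)}$ or $\ka^{O(j)}$ below is at most $z^{j/100}$.

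Fix $i$, write $B=B_i$, and take $S$, $g$ and $\cD$ from Lemma \ref{prog}. For $(\tau,u)\in\bR\times\widehat\bZ$ define $\xi_{\tau,u}\in\Xi$ by
\[
\xi_{\tau,u}(gx)=\e(\tau x)\e(-ux).
\]
We use the standard description of $\Xi$: this homomorphism has kernel $\{(n,n):n\in\bZ\}$, and it identifies $[0,1)\times\widehat\bZ$ with $\Xi$ as measure spaces. Divide $\Sigma_i$ into \emph{cells} $\Sigma_{i,l}$, for $0\le l<X$, according to the condition $l/X\le\tau<(l+1)/X$.

\medskip\noindent\emph{Step 1: there are at most $L^{O(1)}$ non-empty cells.}
Let $B^-=B-\{g,2g,\dots,Xg\}$, so that $|B^-|\le L^{17}|B|$. For $\xi=\xi_{\tau,u}$ we have
\[
X\widehat B(\xi)=\sum_{x\in B^-}\xi(x)\sum_{n\le X}1_B(x+ng)\e(n\tau).
\]
Choose one point $\xi_l$ from each non-empty cell. Cauchy--Schwarz in $x$, followed by the large sieve inequality in $n$, gives $\sum_l|\widehat B(\xi_l)|^2\ll|B^-||B|$. Since $|\widehat B(\xi_l)|\ge N/L^2$, the claim follows.

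\medskip\noindent\emph{Step 2: each cell has residues $c_p$ with the following property.}
Suppose that $\xi_{\tau,u}$ and $\xi_{\tau',u'}=(a/b)\xi_{\tau,u}$ both lie in the cell, where $a,b\le\exp(\ka^6)$ are coprime. Then $u\equiv c_p\pmod p$ for all $p\mid b$, and $u'\equiv c_p\pmod p$ for all $p\mid a$.

To see this we may assume that $a\ne b$. There is an integer $n$ with
\[
b\tau'-a\tau=n=bu'-au.
\]
The fraction $n/(b-a)$ has denominator at most $\exp(\ka^6)$, and lies within $\exp(\ka^6)/X$ of $l/X$. At most one rational number has these two properties; write it as $c/q$ in lowest terms. It depends only on the cell, and $b(qu'-c)=a(qu-c)$. Thus $qu\equiv c\pmod p$ for $p\mid b$, and $qu'\equiv c\pmod p$ for $p\mid a$. Such primes cannot divide $q$. We may therefore take $c_p\equiv c/q\pmod p$ whenever this is defined, and $c_p=0$ otherwise.

\medskip\noindent\emph{Step 3: the choice of $\Theta$.}
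Let $w(\tau)=(\sin(\pi\tau/2)/\tau)^2$. This is at least $1$ on $[0,1]$, and its Fourier transform is supported in $[-1/2,1/2]$. Define measures on $\widehat\bZ$ by
\[
\d\pi_l(u)=\Bigl(\int_\bR|\widehat B(\xi_{\tau,u})|^4w(X\tau-l)\d\tau\Bigr)\d u.
\]
The density is a linear combination of the functions $\e(-ux/g)$ with $x\in2S$ and $|x|\le gX$. So Lemma \ref{sieve} applies to $\pi_l$, once normalised, with the residues from Step 2. Delete from $\Sigma_{i,l}$ the points $\xi_{\tau,u}$ for which $u$ is exceptional in that lemma. Let $\Theta$ consist of what remains of all the cells, for all $i$.

The function $\int|\widehat B(\xi_{\tau,u})|^4\d u$ has period $1$ in $\tau$, and $\sum_{l\in\bZ}w(\tau-l)\ll1$. Hence $\sum_l\pi_l(\widehat\bZ)\ll E(B)$. By Lemma \ref{decomp}(2), the integral of $f^2$ over the deleted points is
\[
\ll K^{4C_0/h}\ka^{-k}\sum_iE(B_i)\le K^{-C_0/h}E.
\]
This gives \eqref{goal1}.

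\medskip\noindent\emph{Step 4: few dilates of a frequency lie in $\Theta$.}
Let $\xi_{\tau,u}\in\Theta\cap\Sigma_{i,l}$, and let $b$ be a divisor of $t(u)$ with $\omega(b)\le2j$. Using Lemma \ref{sieve} repeatedly, we can write $b$ as a product of at most $2j/k=O(1)$ elements of $\cD$ and fewer than $100k$ primes of $P$. By Lemma \ref{prog}, all such $b$ lie in a set, depending only on $i$, of size at most
\[
L^{O(1)}\ka^{O(j)}z^{200k}\le z^{j/25}.
\]

Now let $\xi\in\Xi$ be arbitrary. Suppose that $\lam,\lam'\in\Lambda$, and that $\lam\xi$ and $\lam'\xi$ both lie in $\Theta\cap\Sigma_{i,l}$. Write $\lam'/\lam=a/b$ in lowest terms. Then $ab$ is cube-free and $\omega(ab)\le2j$. By Step 2, the products of the primes dividing $a$ and $b$, respectively, lie in the set just described. So $\lam'/\lam$ has at most $4^jz^{2j/25}\le z^{j/10}$ possible values.

Summing over $i$ and the non-empty cells, we find that at most $z^{j/8}$ elements $\lam\in\Lambda$ have $\lam\xi\in\Theta$. As $\Lambda$ is closed under inversion, the inequality $2xx'\le x^2+x'^2$ gives $\sum_{\lam\in\Lambda}\widehat\sigma_{f_\Theta}(\lam)\le z^{j/8}E$. Since $H(\lam)\ge z^j$ on $\Lambda$, the left-hand side of \eqref{goal2} is at most $j!\,z^{-3j/8}E\le E$. This completes the proof of Proposition \ref{large}.\qed

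\section{The deviation bound and Borel--Cantelli}\label{s7}

\begin{proof}[Proof of Theorem \ref{deviation}]
Put $D(\chi)=\sum_{n\ge1}r(n)\chi(n)$. The Fourier coefficients of $|D|^2$ are the numbers $R(\lam)$, and $\widehat\sigma_f(\lam)=N^2+2R(\lam)$. Hence $|D|^2\d\chi\le\sigma_f$, and $\int|D|^4\d\chi\ll N^6K$ by Theorem \ref{rr}. By Proposition \ref{reduction}, it is enough to show that
\begin{equation}\label{gcdsum}
\int\Pi_T|D|^2\d\chi\ll\cL(K)^{2+6\eps}E+N^3K^{-1-\eps/2}.
\end{equation}
Let $V=\exp(\ka^{2/3})$. We split the integral into three parts.

First consider the set where $\Pi_T>V$. We have
\[
\log\Pi_T=\sum_{p\le T}\frac{2\operatorname{Re}\chi(p)}{\sqrt p}+O(\log\ka),
\]
so independence gives $\int\Pi_T^q\d\chi\le\exp(O(q^2\log\ka))$ for $q\ge1$. Taking $q=\sqrt\ka$, we find that
\[
\int_{\Pi_T>V}\Pi_T^2\d\chi\le V^{2-q}\exp(O(\ka\log\ka))\le K^{-5}.
\]
By Cauchy--Schwarz, this set contributes $O(N^3K^{-2})$ to \eqref{gcdsum}.

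Next take $\theta$, $y$ and $\Theta$ from Proposition \ref{small}. Divide the primes in $(y,T]$ into $O(\log\ka)$ blocks $P\subset(z,z^2]$, where $z=y^{2^i}$ for $i\ge0$. Consider the set where $\Pi_T\le V$ and some $|Z_P|$ exceeds the bound in Proposition \ref{large}. It contributes
\[
\ll V(\log\ka)\bigl(E\exp(-\ka^{4/5})+N^3K^{-2}\bigr)\ll E+N^3K^{-3/2}.
\]

On the remaining set we have
\[
\log\frac{\Pi_T}{\Pi_y}\le O\Bigl(\log\ka+\sqrt{\ka/\log\ka}\sum_{i\ge0}2^{-i/80}\Bigr)=o(\log\cL(K)),
\]
and so $\Pi_T\le\cL(K)^\eps\min(\Pi_y,V)$. By \eqref{par} and Proposition \ref{small},
\[
\int\min(\Pi_y,V)\d\sigma_f\le2\int\Pi_y\d\sigma_{f_\Theta}+2V\|f-f_\Theta\|_2^2\ll\cL(K)^{2+5\eps}E+VN^3K^{-1-\eps}.
\]
This proves \eqref{gcdsum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the sandwiching argument of \cite{ALL}. Fix $s>0$ and $0<\eta<1$, and put $N_j=\lceil(1+\eta)^j\rceil$ and $\beta=1+2\eta$. Since $E(N)$ is increasing, the hypothesis implies that $\sum_j\widetilde E(N_j)\cL(\log N_j)^{2+\eps}$ converges. We may assume that $\eps<1/2$. By Theorem \ref{deviation}, with $\eps/6$ in place of $\eps$, and the Borel--Cantelli lemma, almost every $\alpha$ satisfies
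\[
|F(\alpha,s\beta^{\pm1},N_j)-2s\beta^{\pm1}|\le\eta
\]
for all large $j$. If $N_j\le N\le N_{j+1}$ and $j$ is large, then
\[
\beta^{-1}F(\alpha,s/\beta,N_j)\le F(\alpha,s,N)\le\beta F(\alpha,s\beta,N_{j+1}).
\]
Letting $\eta\to0$ along a sequence shows that $F(\alpha,s,N)\to2s$ almost everywhere. Apply this to all rational $s$, and use the monotonicity of $F$ in $s$.

For the final assertion of the theorem, use the first with $\eps/2$, noting that $\cL(\log N)^{\eps/2}\gg(\log\log N)^2$.
\end{proof}

\section{The divergence theory}\label{s8}

We now prove Theorem \ref{sharp}. As in \cite{Wal,LT}, a good rational approximation to $\alpha$ will make $F(\alpha)$ large. The additional gain comes from progressions whose common differences share many factors.

\begin{lemma}\label{extremal}
For arbitrarily large $M$ there is a set $Q$ of $M$ natural numbers, contained in an interval $[D,2D]$, such that $G(Q)=\cL(M)^{2\sqrt2+o(1)}$ and the least common multiple $\Delta$ of $Q$ is at most $M^{3M}$.
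\end{lemma}

\begin{proof}
Take a set $Q_0$ of size $M_0$ with $G(Q_0)=\cL(M_0)^{2\sqrt2+o(1)}$. Let $k$ be the least integer with $2^{k-1}\ge M_0^2$, and colour $d\in Q_0$ by $\lfloor\log d/\log2\rfloor$ modulo $k$. The GCD form is positive definite, so by Cauchy--Schwarz some colour class $Q_1$ has $G(Q_1)\ge G(Q_0)/k$.

Join $d,d'\in Q_1$ if $H(d/d')\le M_0^2$. The unjoined pairs contribute at most $1$ to $G(Q_1)$, so some connected component $Q$ has $G(Q)\ge G(Q_0)/k-1$. By Theorem \ref{gal}, its size $M$ is $M_0^{1-o(1)}$.

Joined elements lie in the same dyadic interval, by the choice of $k$, and hence so does all of $Q$. Divide $Q$ by its greatest common divisor. Then $\Delta$ divides the product of $H(d/d')$ over the edges of a spanning tree, so $\Delta\le M_0^{2M}\le M^{3M}$.
\end{proof}

\subsection*{The construction}
We build $\cA$ in stages, always appending elements larger than those already chosen. At each stage take $Q$ from Lemma \ref{extremal}, with $M$ large in terms of all earlier stages. Write $G=G(Q)$, and put
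\[
n_0=\lceil M^2(\log M)^4/G^2\rceil=M^{2-o(1)}.
\]
Then $G=\cL(n_0)^{2+o(1)}$ and $2^{n_0}\ge\Delta^{10}$.

First append elements, each more than twice its predecessor, until $M2^{n_0}$ elements have been chosen in all. Then, for $X=2^n$ with $n=n_0,\dots,2n_0-1$ in turn, append the block
\[
B_X=\bigcup_{d\in Q}\{t_d+d,\ t_d+2d,\ \dots,\ t_d+Xd\}.
\]
The shifts $t_d=t_{d,X}$ are chosen to grow so quickly that the progressions are disjoint, and that in any solution of $a_1+a_2=a_3+a_4$ in $B_X$ the two sides use the same pair of progressions. Once $B_X$ has been appended, exactly $2MX$ elements have been chosen.

\subsection*{The energy}
For $d,d'\in Q$ we have $\hgt(d/d')\le X$. So the equation $d(x_1-x_2)=d'(x_3-x_4)$ has at most $3X^3/\hgt(d/d')$ solutions with $1\le x_i\le X$. Hence
\[
E(B_X)\le6X^3MG=6|B_X|^3G/M^2.
\]
The quantity $E(\cdot)^{1/4}$ is monotone, and subadditive on disjoint unions. The rapidly growing elements have energy at most $2N^2$, and the earlier stages are negligible once $N\ge M2^{n_0}$. For $M2^{n_0}\le N\le M2^{2n_0}$ we have $\log N\asymp n_0$, and summing a geometric series over the blocks gives
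\[
E(N)\ll\frac{N^3G}{M^2}\ll\frac{N^3(\log M)^4}{n_0G}=\frac{N^3}{(\log N)\cL(\log N)^{2+o(1)}}.
\]
For smaller $N$ in this stage, we have $E(N)\ll E(N')+N^2$, where $N'$ marks the end of the previous stage. This proves the energy bound in Theorem \ref{sharp}.

\subsection*{The pair correlations}
For $m\in Q$ put $G_m=D^{-1}\sum_{d\in Q}(d,m)$. Then $G_m\ge1$, and the mean of the $G_m$ is at least $G$. For each block $B_X$ and each $m\in Q$, consider the denominators
\[
q=mq',\qquad(q',\Delta)=1,\qquad Y/2<q\le Y:=\frac{XDG_m}{M\log M},
\]
and set $\delta(q)=1/(2MX^2D)$. Within a stage, $q$ determines $m$ and then $X$. Different stages use different $q$, by the choice of $M$. So $\delta$ is well defined, if we let it vanish elsewhere.

Suppose that $|\alpha-c/q|\le\delta(q)$ for one of these denominators, and let $N=2MX$. If $d\in Q$, $1\le x\le X/2$ and $q\mid dx$, then
\[
\|dx\alpha\|\le DX\delta(q)=1/N.
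\]
Since $(d,q)=(d,m)$, there are at least $X(d,m)/(2q)-1$ such $x$. Each accounts for at least $X$ ordered pairs in the corresponding progression. Therefore
\begin{equation}\label{big}
F(\alpha,1,N)\ge\frac1{2M}\sum_{d\in Q}\Bigl(\frac{X(d,m)}{2q}-1\Bigr)=\frac{XDG_m}{4Mq}-\frac12\ge\frac{\log M}4-\frac12.
\end{equation}

It remains to check that $\sum\varphi(q)\delta(q)$ diverges. We have $\varphi(m)/m\ge\varphi(\Delta)/\Delta\gg1/\log M$ and $Y/m\ge\Delta^2$. We use the elementary formula
\[
\sum_{q'\le Z,\ (q',\Delta)=1}\frac{\varphi(q')}{q'}=Z\frac{\varphi(\Delta)}\Delta\prod_{p\nmid\Delta}(1-p^{-2})+O(\Delta\log Z).
\]
For given $X$ and $m$, it yields
\[
\sum_q\varphi(q)\delta(q)\gg\frac{Y^2}{D(\log M)^2}\cdot\frac1{MX^2D}=\frac{G_m^2}{M^3(\log M)^4}.
\]
Sum over $m$, using Cauchy--Schwarz, and then over the $n_0$ values of $X$. Each stage contributes
\[
\gg\frac{n_0G^2}{M^2(\log M)^4}\ge1.
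\]
By Theorem \ref{ds}, almost every $\alpha$ satisfies \eqref{big} at infinitely many stages. This completes the proof of Theorem \ref{sharp}.\qed

\begin{thebibliography}{99}
\bibitem{ABS} C. Aistleitner, I. Berkes and K. Seip, \emph{GCD sums from Poisson integrals and systems of dilated functions}, J. Eur. Math. Soc. 17 (2015).
\bibitem{ALT} C. Aistleitner, T. Lachmann and N. Technau, \emph{There is no Khintchine threshold for metric pair correlations}, Mathematika 65 (2019).
\bibitem{ALL} C. Aistleitner, G. Larcher and M. Lewko, \emph{Additive energy and the Hausdorff dimension of the exceptional set in metric pair correlation problems}, with an appendix by J. Bourgain, Israel J. Math. 222 (2017).
\bibitem{BSh} A. Balog and G. Shakan, \emph{On the sum of dilations of a set}, Acta Arith. 164 (2014).
\bibitem{BM} T. Bera and E. Malavika, \emph{Metric Poissonian pair correlation and additive energy}, arXiv:2506.15274.
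\bibitem{BCGW} T. F. Bloom, S. Chow, A. Gafni and A. Walker, \emph{Additive energy and the metric Poissonian property}, Mathematika 64 (2018).
\bibitem{BMay} T. F. Bloom and J. Maynard, \emph{A new upper bound for sets with no square differences}, Compos. Math. 158 (2022).
\bibitem{BW} T. F. Bloom and A. Walker, \emph{GCD sums and sum-product estimates}, Israel J. Math. 235 (2020).
\bibitem{BS} A. Bondarenko and K. Seip, \emph{Large greatest common divisor sums and extreme values of the Riemann zeta function}, Duke Math. J. 166 (2017).
\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Sommes de G\'al et applications}, Proc. Lond. Math. Soc. 119 (2019).
\bibitem{Cha} M.-C. Chang, \emph{The Erd\H os--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003).
\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020).
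\bibitem{LT} T. Lachmann and N. Technau, \emph{On exceptional sets in the metric Poissonian pair correlations problem}, Monatsh. Math. 189 (2019).
\bibitem{LR} M. Lewko and M. Radziwi\l\l, \emph{Refinements of G\'al's theorem and applications}, Adv. Math. 305 (2017).
\bibitem{LS} N. Linial and M. Saks, \emph{Low diameter graph decompositions}, Combinatorica 13 (1993).
\bibitem{Rio} E. Rio, \emph{Moment inequalities for sums of dependent random variables under projective conditions}, J. Theoret. Probab. 22 (2009).
\bibitem{RR} O. Roche-Newton and M. Rudnev, \emph{On the Minkowski distances and products of sum sets}, Israel J. Math. 209 (2015).
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998).
\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).
\bibitem{Sch} W. M. Schmidt, \emph{A metrical theorem in diophantine approximation}, Canad. J. Math. 12 (1960).
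\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{Wal} A. Walker, \emph{The primes are not metric Poissonian}, Mathematika 64 (2018).
\end{thebibliography}

\end{document}
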